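\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\p{\partial}
\def\Ric{\mathrm{Ric}}
\def\dv{\operatorname{div}}
\def\m{\mathfrak{m}}
\def\mh{\mathfrak{m}_{_H}}
\def\mb{\mathfrak{m}_{_B}}
\def\Ao{\mathring{A}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}

\begin{document}

\title{On Hawking mass and uniqueness of large CMC surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an asymptotically flat $3$-manifold with nonnegative scalar curvature, we show that a large constant mean curvature surface enclosing the horizon, or any point where the metric is not flat, is a leaf of the canonical foliation as soon as it is stable or outer-minimizing. The metric may decay at any rate greater than $\frac12$, and nothing is assumed about the genus or the intrinsic metric of the surface. It follows that the Hawking mass and the Bartnik mass of such surfaces are positive and tend to the ADM mass. For surfaces enclosing a large coordinate ball, we also prove a converse to the theorem of Christodoulou and Yau: nonnegative Hawking mass implies stability.
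\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a connected, orientable, complete Riemannian $3$-manifold whose boundary is empty or a compact minimal surface. We always assume $M$ is asymptotically flat with one end. That is, outside a compact set, $M$ is the exterior of a ball in $\R^3$, where $h=g-\delta$ and the scalar curvature $R$ satisfy
\begin{equation}\label{eq-AF}
|h|+|x||\p h|+|x|^2|\p^2h|=O(|x|^{-q}),\qquad R\in L^1,\qquad R=o(|x|^{-3})
\end{equation}
for some $q\in(\frac12,1)$. We write $\m$ for the ADM mass, and $B_s$ for the bounded region inside the coordinate sphere $S_s$.

By a CMC surface we mean a closed, connected, embedded surface $\Sigma$ of constant mean curvature $H$ which, together with $\p M$, bounds a compact region $\Omega$. We say $\Sigma$ encloses the subsets of $\Omega$. Let $\nu$ be the outward unit normal and $A$ the second fundamental form. The surface is called stable if
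\[
Q(f):=\int_\Sigma|\nabla f|^2-\left(|A|^2+\Ric(\nu,\nu)\right)f^2\ \ge 0
\]
whenever $\int_\Sigma f=0$. It is called outer-minimizing if no surface enclosing $\Omega$ has smaller area. Its Hawking mass is
\[
\mh(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\left(1-\frac1{16\pi}\int_\Sigma H^2\right).
\]
The basic result on the sign of $\mh(\Sigma)$ is due to Christodoulou and Yau.

\begin{thm}[\cite{CY}]\label{thm-CY}
A stable CMC surface satisfies $\int_\Sigma(H^2+\frac23R)\le\frac{64\pi}3$. If it is a sphere, the bound improves to $16\pi$, so that $\mh(\Sigma)\ge0$ when $R\ge0$.
\end{thm}

Miao, Wang and Xie \cite{MWX} asked what can take the place of stability. Suppose $R\ge 0$ and $\p M$ is an outer-minimizing horizon. They proved $\mh(\Sigma)>0$ for a CMC sphere with positive mean and Gauss curvature, provided a scale invariant measure $\zeta$ of its distance from being round satisfies $\zeta<C\sqrt{|\p M|/|\Sigma|}$. They also bounded its Bartnik mass $\mb(\Sigma)$ from above; see \cite{CH} for a recent bound under a spectral condition.

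In this paper we study these questions for large surfaces that are stable or outer-minimizing. There are two reasons for this choice:
\begin{enumerate}
\item[i)] Large surfaces are those on which a quasi-local mass should recover $\m$, and on them the condition on $\zeta$ becomes ever more restrictive.
\item[ii)] The outer-minimizing condition is the one under which the Hawking mass is a lower bound for the ADM mass and the Bartnik mass \cite{HI}.
\end{enumerate}
For these surfaces, no condition on the intrinsic geometry is needed.

\begin{thm}\label{thm-mass}
Suppose $R\ge0$ and $\p M$ is nonempty and outer-minimizing. For each $\eps>0$ there is $V_0$ with the following property. If $\Sigma$ is a stable or outer-minimizing CMC surface with $|\Omega|\ge V_0$, then $\Sigma$ is a sphere,
\[
\m-\eps\le\mh(\Sigma)\le\mb(\Sigma)\le\m,\qquad\text{and}\qquad \mh(\Sigma)\ge\sqrt{\frac{|\p M|}{16\pi}}.
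\]
\end{thm}

The definition of $\mb$ is recalled in Section \ref{sec-app}. Theorem \ref{thm-mass} is a consequence of a classification. If $\m\ne0$ and $\lambda$ is large, there is exactly one CMC surface with $H=2/\lambda$ that is a radial graph $C^1$-close to $S_\lambda$ (Proposition \ref{prop-can}). We denote it by $\Sigma(\lambda)$ and call it a canonical sphere. These spheres are the leaves of the foliation constructed by Huisken and Yau \cite{HY} and, under weaker asymptotics, in \cite{Huang,Nerz,EK}. Our main result is the following.

\begin{thm}\label{thm-main}
Suppose $R\ge0$. Let $p$ be a point of $\p M$ or, if $\p M=\emptyset$, a point with $\Ric(p)\neq0$. There is $V_0$ such that every stable or outer-minimizing CMC surface that encloses $p$ and has $|\Omega|\ge V_0$ is a canonical sphere.
\end{thm}

\begin{remark}
The condition on $p$ cannot be dropped. Carlotto and Schoen \cite{CS} constructed scalar flat metrics with $\m>0$ that satisfy \eqref{eq-AF} and are Euclidean on a half-space. Each interior point of the half-space is enclosed by arbitrarily large Euclidean spheres. Theorem \ref{thm-half} shows that a flat half-space is the only way in which uniqueness can fail for regions that meet a fixed compact set. We make no claim about regions that drift off to infinity; stable examples of this kind are given in \cite{BE}.
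\end{remark}

For surfaces that enclose a large ball, the sign of $R$ plays no role, and a bound on the Hawking mass can replace stability.

\begin{thm}\label{thm-far}
Suppose $\m\ne0$ and let $\delta>0$. There is $\rho_0$ such that a CMC surface enclosing $B_{\rho_0}$ is a canonical sphere if it is stable, or outer-minimizing, or satisfies $\int_\Sigma H^2\le32\pi-\delta$.
\end{thm}

This gives a converse to Theorem \ref{thm-CY}, and a gap for the Hawking mass.

\begin{cor}\label{cor-eq}
Suppose $\m>0$ and let $\eps\in(0,1)$. For a CMC surface $\Sigma$ enclosing a sufficiently large coordinate ball, the following are equivalent:
\begin{enumerate}
\item[a)] $\mh(\Sigma)\ge0$;
\item[b)] $\Sigma$ is stable;
\item[c)] $\Sigma$ is outer-minimizing;
\item[d)] $\Sigma$ is a canonical sphere.
\end{enumerate}
If they fail, then $\mh(\Sigma)\le-(1-\eps)\sqrt{|\Sigma|/16\pi}$.
\end{cor}

We compare these results with earlier work.

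\begin{remark}
Huisken and Yau \cite{HY} proved uniqueness among stable spheres whose inner radius is bounded below by a power of $1/H$, for metrics asymptotic to Schwarzschild. Conditions of this kind also appear in \cite{Huang,Nerz}. Qing and Tian \cite{QT} showed that, for such metrics, it is enough to enclose a fixed large ball. Ma \cite{Ma16} extended this to metrics with decay rate $1$, and Eichmair and Koerber \cite{EK} gave another proof under weaker decay assumptions when $R\geq0$. Ma \cite{MaU} also constructed unstable CMC spheres which show that stability cannot simply be omitted from \cite{QT}. In the exact Schwarzschild metric it can be omitted, by Brendle's theorem \cite{Brendle}.
\end{remark}

\begin{remark}
Stable surfaces that cross a fixed compact set were studied in \cite{EM,CCE}. Carlotto, Chodosh and Eichmair \cite{CCE} ruled them out when $M$ contains no totally geodesic flat plane along which $R$ vanishes. Chodosh and Eichmair \cite{CE} proved uniqueness of all large stable CMC spheres in scalar flat manifolds asymptotic to Schwarzschild. Under general asymptotics, Chodosh, Eichmair, Shi and Yu \cite{CESY} proved uniqueness of large isoperimetric regions. Theorem \ref{thm-main} allows general asymptotics and totally geodesic planes. To our knowledge it is new already for stable spheres, as are the cases of Theorem \ref{thm-far} that do not assume stability.
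\end{remark}

The proof uses the flux of the Einstein tensor against conformal vector fields, which computes the mass (see \cite{MT}). We choose a conformal field that is almost tangent to $\Sigma$ and grows only linearly with the distance from the origin. By the Codazzi equation, its flux through $\Sigma$ is small. By the divergence theorem, the flux is the enclosed mass times the relative displacement of the center of $\Sigma$. This is a form of the balancing condition of \cite{HY,QT}. The choice of field keeps all error terms integrable even when $\Sigma$ crosses the compact part of $M$. In that case the limit region has zero mass, and so is a flat half-space.

The paper is organized as follows. Section \ref{sec-blow} describes large CMC surfaces at every scale, and Section \ref{sec-bal} derives the balancing formula. We prove Theorem \ref{thm-far} in Section \ref{sec-can} and Theorem \ref{thm-main} in Section \ref{sec-nnsc}. Section \ref{sec-app} contains the applications to quasi-local mass.

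\section{Blow-down of large CMC surfaces}\label{sec-blow}

Fix a large $s_0$. Let $r\ge1$ be a smooth function on $M$ that equals $|x|$ where $|x|\ge s_0$ and is less than $s_0$ elsewhere. Euclidean quantities carry a bar, and $\Ao$ is the traceless part of $A$. When taking limits or deforming surfaces, we extend $g$ slightly beyond $\p M$ and count the added collar as part of $\Omega$.

Consider CMC surfaces $\Sigma_j$ such that $|\Omega_j|\to\infty$ and every $\Omega_j$ meets a fixed compact set, which we may assume lies in $B_{s_0}$. Put $\rho_j=\min_{\Sigma_j}r$. The sequence is of \emph{type I} if $\rho_j\to\infty$, in which case $B_{\rho_j}\subset\Omega_j$ for large $j$. It is of \emph{type II} if $\rho_j$ is bounded. We call a sequence of either type \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(S)] each $\Sigma_j$ is stable, and $R\ge0$ if the type is II;
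\item[(O)] each $\Sigma_j$ is outer-minimizing;
\item[(W)] the type is I, and $\int_{\Sigma_j}H^2\le32\pi-\delta$ for a fixed $\delta>0$.
\end{enumerate}
In case (W) only the end of $M$ matters, and we let the metric there vary with $j$ in the family
\begin{equation}\label{eq-gt}
g_t=(1-t)\left(1+\frac{\m}{2|x|}\right)^4\delta+t\,g,\qquad 0\le t\le1 .
\end{equation}
These metrics satisfy \eqref{eq-AF} uniformly and have mass $\m$. Their scalar curvature is $tR+O(r^{-2-2q})$.

We pass to subsequences freely and often drop the index $j$. Constants $C$ are independent of $j$. Comparison with coordinate spheres, at the points where $r$ is largest and smallest, shows that $H=2/\lambda$ with $\lambda>0$, and that
\begin{equation}\label{eq-comp}
\max_\Sigma r\ge\lambda/2,\qquad \rho\le\max\{s_0,2\lambda\}.
\end{equation}

\begin{prop}\label{prop-blow}
For an admissible sequence, $\lambda_j\to\infty$, and there are $C$ and $s_1>s_0$ such that the following hold for large $j$.
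\begin{enumerate}
\item[a)] $\Omega_j\subset B_{C\lambda_j}$, and $|\Sigma_j\cap(B_s\setminus B_{s_0})|\le Cs^2$ for all $s$.
\item[b)] If $x_j\in\Sigma_j$ and $s_j=r(x_j)\to\infty$, a subsequence of $s_j^{-1}\Sigma_j$ converges in $C^2_{loc}(\R^3\setminus\{0\})$ with multiplicity one. The limit is a plane if $s_j/\lambda_j\to0$, and a round sphere of radius $\lim\lambda_j/s_j$ otherwise.
\item[c)] $|A|\le C/r$ on $\Sigma_j$.
\item[d)] Any $x,y\in\Sigma_j$ with $s_1\le r(x)\le r(y)\le2r(x)$ are joined by a curve in $\Sigma_j\setminus B_{s_0}$ of length at most $Cr(x)$, along which $r\ge r(x)/C$.
\end{enumerate}
\end{prop}

We divide the proof into five steps.

\vspace{.2cm}
\noindent\underline{Step 1.} We record a monotonicity formula that ignores the compact part of $M$. Outside $B_{s_0}$ we have $\nabla^2(r^2/2)=g+O(r^{-q})$. Hence $\Delta_\Sigma(r^2/2)\ge2w$, where $w=1-C(r^{-q}+r/\lambda)$. We may assume $w\ge\frac12$ for $s_0\le r\le c\lambda$, with a small constant $c>0$. Put
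\[
I(s)=\int_{\Sigma\cap(B_s\setminus B_{s_0})}w .
\]
In the divergence theorem, the boundary term on $S_{s_0}$ has a favorable sign, so $2I(s)\le s\int_{\Sigma\cap S_s}|\nabla^\Sigma r|$. Since $|\nabla^\Sigma r|^2\le1+Cr^{-q}$, the coarea formula gives
\[
sI'(s)\ge2\left(1-C(s^{-q}+s/\lambda)\right)I(s).
\]
Therefore, with a larger $C$,
\begin{equation}\label{eq-mono}
e^{C(s/\lambda-s^{-q})}s^{-2}I(s)\quad\text{is nondecreasing for }s_0<s\le c\lambda .
\end{equation}
In particular, for all $s\ge s_0$,
\begin{equation}\label{eq-growth}
|\Sigma\cap(B_s\setminus B_{s_0})|\le Cs^2\lambda^{-2}|\Sigma| .
\end{equation}

\vspace{.2cm}
\noindent\underline{Step 2.} We show that $|\Sigma|\le C\lambda^2$. Since $|\Sigma|\to\infty$ by the isoperimetric inequality, this implies $\lambda\to\infty$. Note that $\int_\Sigma H^2=4|\Sigma|/\lambda^2$, so there is nothing to prove under (W).

Assume (S). For type I, \eqref{eq-growth} gives $\int_\Sigma|R|\le C\rho^{-1}\int_\Sigma H^2$. For type II, $R\ge0$. In both cases Theorem \ref{thm-CY} yields
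\begin{equation}\label{eq-22}
\int_\Sigma H^2\le22\pi\qquad\text{for large }j .
\end{equation}

Assume (O). We first observe that a minimal surface $P$ arising as a pointed limit of the $\Sigma_j$, or of their rescalings, is stable for compactly supported variations. Let $\varphi\ge0$ be a compactly supported function on $P$. Push the corresponding piece of $\Sigma_j$ outward by $t\varphi$, and add the region swept out to $\Omega_j$. The boundary of the union lies in the pushed piece and the rest of $\Sigma_j$. So the pushed piece has at least the area of the original one. The same then holds for $P$ and small $t>0$, which gives $Q(\varphi)\ge0$ on $P$. Nonnegative test functions suffice for stability.

It follows that
\begin{equation}\label{eq-curv}
|A|\le C(\lambda^{-1}+r^{-1}).
\end{equation}
Otherwise, rescaling at the maximum of $|A|\min\{\lambda,r\}$ produces a complete, nonflat, two-sided, stable minimal surface in $\R^3$, contrary to \cite{FCS}.

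Now suppose $|\Sigma|/\lambda^2\to\infty$. We adapt the proof of Alexandrov's theorem by Montiel and Ros \cite{MR}. Choose $L=L_j$ with $L\to\infty$, $L/\lambda\to\infty$ and $L^2=o(|\Sigma|)$. Comparing $\Omega$ with $\Omega\cup D$ gives
\begin{equation}\label{eq-outer}
|\Sigma\cap D|\le|\p D\setminus\Omega|
\end{equation}
for every bounded open region $D$. In particular $|\Sigma\cap B_{3L}|=o(|\Sigma|)$.

Every $y\in\Omega\setminus B_L$ lies within distance $2\lambda$ of $\Sigma$. If not, the coordinate ball of radius $\frac32\lambda$ about $y$ lies in $\Omega$. Moving it radially outward until it touches $\Sigma$ then contradicts the maximum principle.

Thus $\Omega\setminus B_L$ is covered by inward normal geodesics from $\Sigma\setminus B_{L/2}$, stopped at the cut locus and at length $2\lambda$. Along them, $\lambda^2$ times the curvature of $M$ tends to zero. Write the principal curvatures of $\Sigma$ as $(1\pm k)/\lambda$ with $k\ge0$. By \eqref{eq-curv}, $k$ is bounded on $\Sigma\setminus B_{L/2}$. Each geodesic has length at most $\lambda((1+k)^{-1}+o(1))$, and the Jacobian at distance $\lambda t$ is $(1-t)^2-k^2t^2+o(1)$. Hence
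\begin{equation}\label{eq-HK}
|\Omega\setminus B_L|\le\lambda\int_{\Sigma\setminus B_{L/2}}\left(\frac13-\frac{k^2}{3(1+k)^3}+o(1)\right).
\end{equation}
In the same way, $|\Omega\cap(B_{2L}\setminus B_L)|\le C\lambda|\Sigma\cap B_{3L}|=o(\lambda|\Sigma|)$.

Apply the identity $\int_\Sigma\dv_\Sigma X=H\int_\Omega\dv X$ to $X=\chi(r/L)\,x$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. We get
\[
(2+o(1))|\Sigma|=(6+o(1))\lambda^{-1}|\Omega\setminus B_L| .
\]
With \eqref{eq-HK}, this shows $\int_{\Sigma\setminus B_{L/2}}k^2=o(|\Sigma|)$.

By \eqref{eq-outer}, coordinate balls of radius $10\lambda$ outside $B_{L/2}$ contain area at most $C\lambda^2$. Fubini's theorem then gives points $x_j\in\Sigma\setminus B_L$ such that the integral of $k^2$ over $\Sigma\cap\{|x-x_j|<10\lambda\}$ is $o(\lambda^2)$. By \eqref{eq-curv}, the sheet of $\lambda^{-1}(\Sigma-x_j)$ through the origin converges to an umbilic surface with $H=2$, that is, to a unit sphere. As $\Sigma$ is connected, this sheet is all of $\Sigma$. So $|\Sigma|/\lambda^2\to4\pi$, a contradiction.

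\vspace{.2cm}
\noindent\underline{Step 3.} We identify the limit at scale $\lambda$. Outside $B_\lambda$, the local monotonicity formula shows that each ball of radius $c\lambda$ centered on $\Sigma$ contains area at least $\lambda^2/C$. Together with Step 2, \eqref{eq-comp}, \eqref{eq-growth} and the connectedness of $\Sigma$, this proves a).

We use Allard's compactness and regularity theorems \cite{Allard} in their Riemannian form. On $\R^3\setminus\{0\}$, the surfaces $\lambda^{-1}\Sigma$ converge to an integral varifold $V$. The regions $\lambda^{-1}\Omega$ converge to a bounded set $U$ of finite perimeter. By the local lower area bounds, the surfaces also converge to the support of $V$ in the local Hausdorff sense. By \eqref{eq-comp}, $V\ne0$. We have
\begin{equation}\label{eq-fv}
\int\dv_VX\,dV=2\int_U\dv X
\end{equation}
for $X$ supported away from the origin. By a), the mass of $V$ in $\{|x|<t\}$ is at most $Ct^2$, so a cutoff argument extends \eqref{eq-fv} to all $X$. Since the perimeter measure of $U$ is at most $\|V\|$, we get $|H_V|\le2$.

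We claim that $V$ is the reduced boundary of $U$ with multiplicity one.

Under (S) or (W), the mass of $V$ is less than $8\pi$, by \eqref{eq-22} or by assumption. The density of $V$ at any point is at most $\frac1{16\pi}\int|H_V|^2<2$; see \cite[Appendix A]{KS}. So the density is one almost everywhere. Near such points the surfaces converge as single graphs, and the claim follows.

Under (O), \eqref{eq-curv} shows that, away from the origin, the surfaces converge locally as finitely many ordered graphs. If two limit graphs agreed on a set of positive area, so would two adjacent ones. Adjacent graphs have opposite outward normals, hence opposite nonzero mean curvature vectors. This is impossible, and the claim follows again.

Delgadino and Maggi \cite[Theorem 1]{DM} proved that a set of finite perimeter and finite volume with constant distributional mean curvature is a finite union of disjoint open balls of equal radius. By \eqref{eq-fv}, this applies to $U$, and the radius is one.

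Under (S) or (W), there is only one ball, because the mass of $V$ is less than $8\pi$. Under (O), suppose there are several. Since $\Sigma$ is connected, two of them are tangent. Let $D$ be the solid cylinder of radius $t$ and height $4t^2$ centered at the point of tangency, with axis normal to both balls. Its top and bottom lie in $\lambda^{-1}\Omega$ for large $j$. So \eqref{eq-outer} gives $2\pi t^2\le\|V\|(D)\le8\pi t^3$, which is false for small $t$.

Hence $V$ is a unit sphere with multiplicity one. Allard's theorem and Schauder estimates now give b) when $s_j/\lambda_j$ is bounded away from zero.

\vspace{.2cm}
\noindent\underline{Step 4.} Suppose $s_j\to\infty$ and $s_j/\lambda_j\to0$. By a), the surfaces $s_j^{-1}\Sigma_j$ converge on $\R^3\setminus\{0\}$ to a nonzero stationary integral varifold $W$. As in Step 3, $W$ is stationary in all of $\R^3$. Apply \eqref{eq-mono} between the radii $ts_j$ and $\eta\lambda_j$. Letting $j\to\infty$ and then $\eta\to0$, we find
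\[
\|W\|(\{|x|<t\})\le\pi t^2\qquad\text{for all }t>0,
\]
because $V$ has density at most one at the origin. By the monotonicity formula, $W$ is a plane with multiplicity one. This completes the proof of b).

\vspace{.2cm}
\noindent\underline{Step 5.} A plane or a sphere remains connected when a point is removed. So for a suitable $s_1$, d) holds, and c) holds outside $B_{s_1}$; otherwise we would obtain points $x_j$ contradicting b).

It remains to bound $A$ in $B_{s_1}$ for type II. Under (O), this is \eqref{eq-curv}. Under (S), note that on a punctured unit sphere there is a compactly supported $f$ with $\int|\nabla f|^2-2f^2<0$. By Step 3, for some $\eta>0$ there are functions supported in $\Sigma\setminus B_{\eta\lambda}$ with $Q<0$. It follows that
\begin{equation}\label{eq-strong}
Q(f)\ge0\qquad\text{for all $f$ supported in }\Sigma\cap B_{\eta\lambda}.
\end{equation}
Otherwise a combination of two functions with disjoint supports would have zero mean and $Q<0$. If $r|A|$ were unbounded, rescaling at its maximum would now contradict \cite{FCS}, as before. This completes the proof of Proposition \ref{prop-blow}.

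\section{A balancing formula}\label{sec-bal}

In this section $\Sigma_j$ is an admissible sequence. Since $H$ is constant, the Codazzi equation reads
\begin{equation}\label{eq-cod}
\dv_\Sigma\Ao=\Ric(\nu,\cdot).
\end{equation}

\begin{lemma}\label{lem-hopf}
$|\Ao|\le Cr^{-1-q}$ on $\Sigma_j$.
\end{lemma}

\begin{proof}
Suppose $\Lambda_j=\max r^{1+q}|\Ao|\to\infty$, and let the maximum be attained at $x_j$. By Proposition \ref{prop-blow} c), $s_j=r(x_j)\to\infty$. On $s_j^{-1}\Sigma_j$, let $T_j$ be the multiple of $\Ao$ that has norm one at $x_j/s_j$. By \eqref{eq-AF} and \eqref{eq-cod},
\[
|T_j|\le|x|^{-1-q},\qquad|\dv T_j|\le C\Lambda_j^{-1}|x|^{-2-q}.
\]
On a surface, the divergence is elliptic on traceless symmetric $2$-tensors. By interior $W^{1,p}$ estimates and Proposition \ref{prop-blow} b), $T_j$ converges locally uniformly to a nonzero tensor $T$ on $\Pi\setminus\{0\}$, where $\Pi$ is a plane or a sphere. The tensor $T$ is traceless and divergence free, so it is the real part of a holomorphic quadratic differential.

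Since $|T|\le|x|^{-1-q}$ and $0<q<1$, this differential has at most a simple pole at the origin. If $\Pi$ is a plane, its coefficient is $O(|z|^{-2})$, so it has at most a double pole at infinity. But a nonzero meromorphic quadratic differential on $S^2$ has at least four poles, counted with multiplicity. This is a contradiction.
\end{proof}

Next we fit a Euclidean sphere to $\Sigma$. The error must be small compared with $r$, and not only with $\lambda$.

\begin{lemma}\label{lem-fit}
There are $c=c_j\in\R^3$, $\ell=\ell_j>0$ and a constant $s_2$ such that, with $\sigma=\max\{\rho,s_2\}$ and
\[
f(x)=\frac{|x-c|^2-\ell^2}{2\lambda},
\]
we have $|c|\le C\lambda$, $|f(0)|\le C\sigma$, and
\begin{equation}\label{eq-fit}
\left|\bar\nu-\frac{x-c}\lambda\right|\le Cr^{-q},\qquad|f|\le Cr^{1-q}\qquad\text{on }\Sigma\setminus B_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem-hopf} and Proposition \ref{prop-blow} c), $\bar A=\lambda^{-1}\bar g+O(r^{-1-q})$ outside $B_{s_0}$. So $N=\bar\nu-x/\lambda$ satisfies $|dN|\le Cr^{-1-q}$. Let $x_*$ be a point of $\Sigma$ where $r$ is largest, and put $c=-\lambda N(x_*)$. Then $|c|\le C\lambda$.

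As $\Sigma$ is connected, any $x\in\Sigma\setminus B_{s_1}$ is linked to $x_*$ by a chain of points at radii $r(x),2r(x),4r(x),\dots$. Join consecutive points by Proposition \ref{prop-blow} d) and sum the geometric series. This gives $|N(x)-N(x_*)|\le Cr(x)^{-q}$, which is the first estimate in \eqref{eq-fit}.

Take $s_2$ so large that the curves in d) which start outside $B_{s_2}$ stay outside $B_{s_1}$. Choose $x_0\in\Sigma\cap S_\sigma$ and put $\ell=|x_0-c|$, so that $f(x_0)=0$. The Euclidean gradient of $f$ is $(x-c)/\lambda$. It is bounded on $B_{C\lambda}$, which gives $|f(0)|\le C\sigma$. Its component tangent to $\Sigma$ is $O(r^{-q})$. Summing along a chain from $x_0$ outward, and using $q<1$, we obtain the second estimate.
\end{proof}

Let $a$ be a unit vector with $c=-|c|a$, and put $\theta=|c|/\lambda$. Consider the Euclidean conformal Killing field
\[
Z=\frac1\lambda\left(\la a,x-c\ra(x-c)-\frac12\left(|x-c|^2+\ell^2\right)a\right).
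\]
Direct calculation shows $\la Z,x-c\ra=\la a,x-c\ra f$, and
\begin{equation}\label{eq-Z}
Z=b+\theta x+\lambda^{-1}Y,\qquad b=f(0)a,\qquad Y=\la a,x\ra x-\tfrac12|x|^2a .
\end{equation}
By Lemma \ref{lem-fit}, $|b|\le C\sigma$. Thus
\begin{equation}\label{eq-Zbd}
|Z|\le C(\sigma+r),\qquad|\p Z|\le C\qquad\text{on }\Omega\setminus B_{s_0},
\end{equation}
and by \eqref{eq-fit},
\begin{equation}\label{eq-Znu}
|g(Z,\nu)|\le Cr^{1-q}\qquad\text{on }\Sigma\setminus B_\sigma .
\end{equation}

Let $G=\Ric-\frac12Rg$. Fix a smooth function $\chi$ that vanishes on $B_{s_0}$ and equals one outside $B_{2s_0}$, and put $X=\chi Z$. Since $\dv G=0$, we have $\int_\Omega\la G,\nabla X\ra=\int_\Sigma G(X,\nu)$. Split $X$ into its normal and tangential parts along $\Sigma$, and integrate \eqref{eq-cod} by parts. This gives
\begin{equation}\label{eq-bal}
\int_\Omega\la G,\nabla X\ra=\int_\Sigma\left(G(\nu,\nu)+|\Ao|^2\right)g(X,\nu)-\la\Ao,\nabla X\ra .
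\end{equation}

We estimate the two integrands. For any Euclidean conformal Killing field $Z'$, the traceless symmetric part of $\nabla Z'$ is $O(r^{-q}|\p Z'|+r^{-1-q}|Z'|)$. Hence
\begin{equation}\label{eq-bulk}
|\la G,\nabla Z'\ra|\le C\left(|R|+r^{-2-2q}\right)|\p Z'|+Cr^{-3-2q}|Z'| .
\end{equation}
By Lemma \ref{lem-hopf}, \eqref{eq-Zbd} and \eqref{eq-Znu}, the integrand on the right of \eqref{eq-bal} is $O(r^{-1-2q})$ outside $B_\sigma$. By Proposition \ref{prop-blow} a), for $s\ge\sigma$,
\begin{equation}\label{eq-tail}
\Sigma\setminus B_s\text{ contributes at most }Cs^{1-2q}\text{ to the right side of \eqref{eq-bal}.}
\end{equation}

\begin{prop}\label{prop-center}
Suppose $\m\ne0$ and the sequence is of type I. Then $\lambda_j^{-1}\Sigma_j$ converges in $C^2$ to the unit sphere centered at the origin. Moreover,
\begin{equation}\label{eq-area}
4\pi-\frac{|\Sigma_j|}{\lambda_j^2}=\frac{8\pi\m+o(1)}{\lambda_j},
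\end{equation}
so that $\mh(\Sigma_j)\to\m$.
\end{prop}

\begin{proof}
Here $\sigma=\rho\to\infty$. By \eqref{eq-tail}, the right side of \eqref{eq-bal} tends to zero. We evaluate the left side on the three terms of \eqref{eq-Z}.

The flux of $G(b,\cdot)$ through $S_s$ tends to zero as $s\to\infty$. So by \eqref{eq-bulk},
\begin{equation}\label{eq-trans}
\left|\int_\Omega\la G,\nabla(\chi b)\ra\right|=\left|\int_{M\setminus\Omega}\la G,\nabla b\ra\right|\le C|b|\rho^{-2q}\le C\rho^{1-2q}\to0 .
\end{equation}
The mass is given by $\lim_{s\to\infty}\int_{S_s}G(x,\nu)=-8\pi\m$; see \cite{MT}. Since $\Omega\supset B_\rho$, \eqref{eq-bulk} yields
\begin{equation}\label{eq-dil}
\int_\Omega\la G,\nabla(\chi x)\ra\to-8\pi\m .
\end{equation}
On $\Omega\subset B_{C\lambda}$, the integrand for $\lambda^{-1}\chi Y$ is at most $C(|R|+r^{-2-2q})\min\{1,r/\lambda\}$. Its integral tends to zero by dominated convergence.

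Thus $\m\theta\to0$, and so $c/\lambda\to0$. The convergence of $\lambda^{-1}\Sigma$ follows from \eqref{eq-fit} and Proposition \ref{prop-blow} b).

Now $r/\lambda\to1$ on $\Sigma$, and $|c|\le C\rho$. So \eqref{eq-trans} and \eqref{eq-dil} give $\int_\Sigma G(x-c,\nu)\to-8\pi\m$. By \eqref{eq-fit}, $x-c=\lambda\nu+O(\lambda^{1-q})$. Hence $\lambda\int_\Sigma G(\nu,\nu)\to-8\pi\m$. By the Gauss equation, the Gauss curvature of $\Sigma$ is
\[
K=\lambda^{-2}-G(\nu,\nu)-\tfrac12|\Ao|^2 .
\]
Integrating, and using $\int_\Sigma|\Ao|^2=O(\lambda^{-2q})=o(\lambda^{-1})$, we obtain \eqref{eq-area}.
\end{proof}

\section{The canonical spheres}\label{sec-can}

For $\lambda$ large, let $\mathcal G_\lambda$ be the set of radial graphs $\{\lambda(1+u(\omega))\omega:\omega\in S^2\}$ with $|u|+|\nabla u|\le\frac1{10}$. Versions of the next result are known \cite{Nerz,EK}, and the link between the Hawking mass and the small eigenvalues of $Q$ appears in \cite{Nerz}. We include a proof of the form we need.

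\begin{prop}\label{prop-can}
Suppose $\m\neq0$. For every large $\lambda$, exactly one surface $\Sigma(\lambda)\in\mathcal G_\lambda$ has constant mean curvature $2/\lambda$. It is outer-minimizing, and $\mh(\Sigma(\lambda))\to\m$ as $\lambda\to\infty$. If $\m>0$, it is stable.
\end{prop}

\begin{proof}
Consider any sequence $\Sigma_j\in\mathcal G_{\lambda_j}$, with $\lambda_j\to\infty$, that has mean curvature $2/\lambda_j$ in metrics $g_{t_j}$ from \eqref{eq-gt}. Then $\int_{\Sigma_j}H^2\le20\pi$ for large $j$, so (W) holds and Proposition \ref{prop-center} applies. In particular $u_j\to0$ in $C^2$. We show that $Q$ is nondegenerate for large $j$.

Rescale by $\lambda^{-1}$ and put $\eps=\lambda^{-q}$, so that $\eps^2=o(\lambda^{-1})$. After rescaling, $H=2$ and $R=o(\lambda^{-1})$. By Lemmas \ref{lem-hopf} and \ref{lem-fit}, $\Sigma$ is a graph with $C^2$ norm $O(\eps)$ over a unit sphere. Its metric is therefore $O(\eps)$-close in $C^1$ to the round metric $g_*$. Solving the Beltrami equation, we may write it as $e^{2w}g_*$ with $\sup|w|=O(\eps)$. Then, with integrals taken in $g_*$,
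\[
Q(f)=\int_{S^2}|\nabla f|^2-\Psi f^2,\qquad\Psi=e^{2w}\left(|A|^2+\Ric(\nu,\nu)\right)=2+O(\eps).
\]
The Gauss equation and $Ke^{2w}=1-\Delta w$ also give
\[
\Psi=3e^{2w}-1+\Delta w+o(\lambda^{-1}).
\]

Let $\varphi=\la v,\omega\ra$ with $v\in\R^3$ and $|v|=1$. Then $\varphi^2=\frac13+\psi$, where $\Delta\psi=-6\psi$. We have
\[
\int(\Delta w)\varphi^2=-6\int w\psi,\qquad 3\int e^{2w}\varphi^2=|\Sigma|+6\int w\psi+O(\eps^2).
\]
The terms in $w\psi$ cancel in $Q(\varphi)$. By \eqref{eq-area},
\begin{equation}\label{eq-Q}
Q(\varphi)=4\pi-|\Sigma|+o(\lambda^{-1})=\frac{8\pi\m+o(1)}\lambda .
\end{equation}

Decompose a function as $f=f_0+\varphi+f_2$, into spherical harmonics of degree $0$, degree $1$, and degree at least $2$. Below, norms are in $L^2$. Suppose $f\neq0$ is in the kernel of $Q$. Then $(\Delta+2)f=(2-\Psi)f$, so $\|f-\varphi\|\le C\eps\|\varphi\|$. Hence
\[
0=Q(f,\varphi)=Q(\varphi)-\int(\Psi-2)(f-\varphi)\varphi=Q(\varphi)+O(\eps^2)\|\varphi\|^2 .
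\]
This contradicts \eqref{eq-Q}, so $Q$ is nondegenerate.

If instead $\int e^{2w}f=0$, then $|f_0|\le C\eps\|f\|$, and
\[
Q(f)\ge Q(\varphi)+\|f_2\|^2-C\eps\|\varphi\|\|f_2\|-C\eps^2\|\varphi\|^2 .
\]
By \eqref{eq-Q}, this is nonnegative when $\m>0$. So $\Sigma$ is stable in that case.

We have shown the following for each large $\lambda$: for all $t\in[0,1]$, every surface in $\mathcal G_\lambda$ with mean curvature $2/\lambda$ in $g_t$ is nondegenerate, and its graph function is small in $C^2$. By Schauder estimates and the implicit function theorem, the number of such surfaces is finite and independent of $t$. At $t=0$, the connected group $SO(3)$ acts on this finite set, and so fixes each element. Thus each element is a coordinate sphere, and exactly one coordinate sphere in $\mathcal G_\lambda$ has the required mean curvature. So the number is one.

Finally, the dilates $s\Sigma(\lambda)$, $s\ge1$, foliate the exterior of $\Sigma(\lambda)$ by surfaces of positive mean curvature. By the divergence theorem, $\Sigma(\lambda)$ is outer-minimizing.
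\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-far}]
If the theorem fails, there is an admissible sequence of type I that contains no canonical sphere. By Proposition \ref{prop-center}, $\Sigma_j\in\mathcal G_{\lambda_j}$ for large $j$. By Proposition \ref{prop-can}, $\Sigma_j=\Sigma(\lambda_j)$, a contradiction.
\end{proof}

\section{Manifolds with nonnegative scalar curvature}\label{sec-nnsc}

We now treat surfaces that cross a fixed compact set. We use the positive mass theorem for half-spaces of Almaraz, Barbosa and de Lima \cite{ABL}, together with the formula of de Lima, Gir\~ao and Montalb\'an \cite{LGM} for that mass. The case we need is the following.

\begin{thm}[\cite{ABL,LGM}]\label{thm-ABL}
Let $N$ be a connected, orientable, complete $3$-manifold with minimal boundary and $R\ge0$. Suppose that, outside a compact set, $N$ has coordinates in $\{y^3\ge0,\ |y|>1\}$ in which \eqref{eq-AF} holds, and that $\{y^3=0\}$ is totally geodesic. Then the mass of $N$ is a negative multiple of
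\[
\lim_{s\to\infty}\int_{\{|y|=s\}}G(y^i\p_{y^i},\nu).
\]
It is nonnegative, and it vanishes only if $N$ is isometric to a Euclidean half-space.
\end{thm}

\begin{thm}\label{thm-half}
Suppose $R\ge0$. Let $\Sigma_j$ be stable or outer-minimizing CMC surfaces that meet a fixed compact set and have $|\Omega_j|\to\infty$. Then a subsequence of $\Omega_j$ converges, smoothly on compact sets, to a region isometric to a Euclidean half-space.
\end{thm}

\begin{proof}
A subsequence is admissible of type II. We proceed in three steps. The first follows the analysis of limit planes in \cite{EM,CCE}.

\vspace{.2cm}
\noindent\underline{Step 1.} We describe the limit of $\Sigma_j$. Since $\Sigma_j$ is connected and $\rho_j$ is bounded, every plane arising in Proposition \ref{prop-blow} b) passes through the origin. After increasing $s_1$, the following therefore holds for each fixed $s>s_1$ and all large $j$: the set $\Sigma_j\cap\{s_1\le r\le s\}$ is an annulus, which meets each coordinate sphere transversally in one circle close to a great circle.

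By Proposition \ref{prop-blow} c), the surfaces $\Sigma_j$, based at points of $S_{s_1}$, converge to a complete, connected, two-sided, immersed minimal surface $P$. It does not touch $\p M$, by the maximum principle. It is stable for compactly supported variations, by \eqref{eq-strong} or by Step 2 of Section \ref{sec-blow}. The part of $P$ where $r\ge s_1$ is a single annular end $E$.

We may assume $\theta$, $a$ and $b$ in \eqref{eq-Z} converge, and we use the same letters for their limits. By \eqref{eq-fit}, $|\bar\nu-\theta a|\le Cr^{-q}$ far out on $E$. Hence $\theta=1$. Rotate the coordinates so that $a=-e_3$. Then, outside a compact set, $E$ is a graph $x^3=u(x')$ over the $x'=(x^1,x^2)$ plane. By Lemma \ref{lem-hopf},
\begin{equation}\label{eq-u}
|\p^iu|\le C|x'|^{1-q-i},\qquad i=0,1,2 .
\end{equation}

A complete, noncompact, orientable, stable minimal surface in an orientable manifold with $R\ge0$ is conformally a plane or is a flat cylinder \cite{FCS,Miyaoka}. As $E$ has quadratic area growth, $P$ is conformally a plane. So $\p E$ bounds a compact disk in $P$. By \eqref{eq-u} and the Gauss--Bonnet theorem, $\int_PK=0$.

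On $P$, the stability inequality reads
\[
\int_P|\nabla f|^2+Kf^2\ge\frac12\int_P(R+|A|^2)f^2 .
\]
Take logarithmic cutoff functions $f_i\to1$ with $\int_P|\nabla f_i|^2\to0$. They give $A=0$ and $R=0$ on $P$. Testing with $f_i+t\varphi$, for compactly supported $\varphi$ and $t$ of either sign, gives $K=0$. By the Gauss and Codazzi equations,
\begin{equation}\label{eq-P}
A=0\qquad\text{and}\qquad G(\nu,\cdot)=0\qquad\text{on }P .
\end{equation}

For large $j$, the single circle $\Sigma_j\cap S_{s_1}$ bounds a disk in $\Sigma_j$ close to $P\setminus E$. Since $\Sigma_j$ is connected, this disk is all of $\Sigma_j\cap B_{s_1}$. So $\Sigma_j\to P$ smoothly on compact sets, with multiplicity one.

The surface $P$ is embedded. Indeed, as a limit of embedded surfaces it has no transversal self-intersection. As it is complete and totally geodesic, a self-tangency would make it a multiple cover, and it has only one sheet at infinity. Thus $\Omega_j$ converges to a connected region $\Omega_\infty$ with boundary $P\cup\p M$.

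\vspace{.2cm}
\noindent\underline{Step 2.} We pass to the limit in \eqref{eq-bal}. Here $\sigma$ is bounded, and $Z\to b+x$ on compact sets. By \eqref{eq-P}, the integrand on the right tends to zero on compact sets. With \eqref{eq-tail}, this shows the right side tends to zero. By \eqref{eq-Zbd} and \eqref{eq-bulk}, the integrand on the left is dominated by $C(|R|+r^{-2-2q})$. Therefore
\begin{equation}\label{eq-zero}
\int_{\Omega_\infty}\la G,\nabla(\chi(b+x))\ra=0,
\end{equation}
and the integral converges absolutely.

\vspace{.2cm}
\noindent\underline{Step 3.} We show that \eqref{eq-zero} is the vanishing of a mass. Since $P$ is totally geodesic, $\p^2u$ is a polynomial in $\p u$ whose coefficients are Christoffel symbols of $g$. So \eqref{eq-u} also holds for $i=3$.

Let $\beta$ be a smooth function on $\R^3\setminus\{0\}$, homogeneous of degree zero, that equals one for $|x^3|\le|x'|$ and zero for $|x^3|\ge2|x'|$. Near infinity, put
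\[
y=x-\beta(x)u(x')e_3 .
\]
In these coordinates $g$ satisfies \eqref{eq-AF}, the region $\Omega_\infty$ is $\{y^3\ge0\}$, and $y^i\p_{y^i}=b+x+O(r^{1-q})$.

Apply the divergence theorem to \eqref{eq-zero}. By \eqref{eq-P}, there is no flux through $P$. Since $G=O(r^{-2-q})$ and $q>\frac12$, we obtain
\[
\lim_{s\to\infty}\int_{\Omega_\infty\cap\{|y|=s\}}G(y^i\p_{y^i},\nu)=0 .
\]
By Theorem \ref{thm-ABL}, $\Omega_\infty$ is isometric to a Euclidean half-space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Since $M$ is not Euclidean space, $\m>0$ by the positive mass theorem \cite{SY}. Suppose the theorem fails. Then there is a sequence of stable or outer-minimizing CMC surfaces, none of them canonical, with $p\in\Omega_j$ and $|\Omega_j|\to\infty$. By Theorem \ref{thm-far}, $\rho_j$ is bounded. By Theorem \ref{thm-half}, a subsequence of $\Omega_j$ converges to a flat half-space $\Omega_\infty$, which contains $p$ and $\p M$. A half-space has no compact boundary component, so $\p M=\emptyset$. But then $\Ric(p)\ne0$, a contradiction.
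\end{proof}

\section{Applications of Theorems \ref{thm-main} and \ref{thm-far}}\label{sec-app}

We use the outer-minimizing version of the Bartnik mass \cite{Bartnik,Bray}. For a sphere $\Sigma$, it is the infimum of the ADM mass over asymptotically flat metrics with $R\ge0$ on the exterior of a ball, whose boundary is outer-minimizing and has the same metric and mean curvature as $\Sigma$. By the work of Huisken and Ilmanen \cite{HI}, $\mh(\Sigma)\le\mb(\Sigma)$.

\begin{proof}[Proof of Theorem \ref{thm-mass}]
By Theorem \ref{thm-main}, $\Sigma=\Sigma(\lambda)$, and $\lambda\to\infty$ as $|\Omega|\to\infty$. By Proposition \ref{prop-can}, $\mh(\Sigma)\to\m$ and $\Sigma$ is outer-minimizing. So the exterior of $\Sigma$ in $M$ is one of the competitors in the definition of $\mb(\Sigma)$. This proves the first chain of inequalities.

By the Riemannian Penrose inequality \cite{Bray}, $\m\ge\sqrt{|\p M|/16\pi}$, with equality only if the end of $M$ is Schwarzschild. If the inequality is strict, the last assertion follows from $\mh(\Sigma)\to\m$. If equality holds, the large spheres of symmetry are canonical by Theorem \ref{thm-far}, and their Hawking mass equals $\m$.
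\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-eq}]
Condition a) means $\int_\Sigma H^2\le16\pi$. So each of a), b) and c) implies d), by Theorem \ref{thm-far}. By Proposition \ref{prop-can}, d) implies the other three. If d) fails, Theorem \ref{thm-far} with $\delta=16\pi\eps$ gives $\int_\Sigma H^2>16\pi(2-\eps)$, which yields the stated bound on $\mh(\Sigma)$.
\end{proof}

\end{document}
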